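\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\F}{\mathbf F}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\title[Effective equidistribution in products of $\SL_2$]{A short proof of polynomially effective equidistribution in products of $\SL_2$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short and complete proof of the effective equidistribution theorem for expanding unipotent orbits in $S$-arithmetic quotients of products of $\SL_2$, whose proof was outlined by Lindenstrauss, Mohammadi and Yang.

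Instead of raising the dimension step by step, we examine a limit of orbits of least possible dimension. A minimum principle shows that its M\"obius projections are exceptionally small. An elementary projection theorem then places it on a coset of an intermediate group. No sum-product theorem is used.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $\mathbf K$, a finite set $S$ of places containing the archimedean ones, and a semisimple $\mathbf K$-group $\mathbf G$ which over $\mathbb C$ is a product of copies of $\SL_2$. Put $G=\mathbf G(\mathbf K_S)$, take a lattice $\Gamma$ commensurable with $\mathbf G(\mathcal O_S)$, and write $m_X$ for the invariant probability measure on $X=G/\Gamma$.

Let $H\subset G$ be a continuously embedded copy of $\SL_2(\F)$, where $\F$ is a local field of characteristic zero. Let $\varpi$ be a uniformizer of $\F$, or $e^{-1}$ if $\F$ is archimedean, and write $|\varpi|=1/q$. In $H$ we have the elements
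\[
a_t=\begin{pmatrix}\varpi^{-t}&0\\0&\varpi^t\end{pmatrix}\quad(t\in\mathbb Z),
\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}\quad(r\in\F).
\]
The unit ball $B\subset\F$ is given Haar measure one.

Distances and the injectivity radius $\inj(x)$ come from a right invariant metric on $G$ which near the identity is comparable to a matrix norm. An orbit $Mx$ of a closed subgroup is periodic if it carries a finite invariant measure. Its volume is computed with the Haar measure that gives mass one to the intersection of $M$ with a fixed compact neighbourhood of the identity.

\begin{thm}\label{thm:main}
There are $A,\kappa>0$ and a Sobolev norm $\mathcal S$, depending only on $X$ and $H$, with the following property. Let $x_0\in X$, let $R\geq A(1+|\log\inj(x_0)|)$, and let $T\geq AR$ be an integer. Then one of the following holds.
\begin{enumerate}
\item For all $\varphi\in C_c^\infty(X)$,
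\[
\Bigl|\int_B\varphi(a_Tu_rx_0)\,dr-\int\varphi\,dm_X\Bigr|\leq\mathcal S(\varphi)\,q^{-\kappa R}.
\]
\item There are a closed subgroup $M\supset H$ and a periodic orbit $Mx\neq X$ with
\[
\vol(Mx)\leq q^R\quad\text{and}\quad \operatorname{dist}(x,x_0)\leq q^{-2T+R}.
\]
\end{enumerate}
\end{thm}

This is Theorem~1.1 of Lindenstrauss, Mohammadi and Yang \cite{LMY}, an effective form of theorems of Ratner and Shah. There the distance in (2) is $T^Aq^{-2T+AR}$, and the condition $Mx\neq X$ is implicit. Earlier polynomial rates are due to Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW,Yang,LMWY} and to Lin \cite{Lin}. B\'enard and He \cite{BH} obtained them for random walks.

The argument outlined in \cite{LMY} has the three phases of Bourgain and Gamburd \cite{BG}: a closing lemma, an increase of dimension, and a spectral gap. The difficulty lies in the second phase, where intermediate groups obstruct the increase. In \cite{LMY} it requires a sum-product theorem over products of local fields and the Balog--Szemer\'edi--Gowers theorem. The resulting local obstructions are then assembled into a group by an analysis at four scales and along stable and unstable leaves.

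We replace this phase by two observations. First, an orbit of \emph{least} dimension turns the trivial projection estimates into equalities at earlier times and at small scales. Adding these equalities shows that a global, nonlinear projection of the orbit has only one third of its dimension. Second, this projection is a M\"obius map, so it becomes linear when one point is sent to infinity. In the linear problem a Cauchy--Schwarz argument produces a subspace. Sending a second point to infinity then produces the intermediate group. All local fields are treated at once, and no additive combinatorics or Margulis functions are needed. Since we argue by compactness, we do not obtain numerical values for $A$ and $\kappa$.

Several ideas are borrowed. Our bookkeeping is Hrushovski's coarse dimension \cite{Hr}, as presented by Bays and Breuillard \cite{BB}. Extremal configurations are familiar from the Kakeya problem, see \cite{WZ}. Lemma~\ref{lem:linear} takes the place of \cite[Theorem~2.2]{LMY}. It combines the count behind Marstrand's theorem with the Loomis--Whitney inequality; Marstrand's theorem also underlies the short proofs in \cite{OSW}. The passage from inversions to a subalgebra is in the spirit of Hua's identity. Lemma~\ref{lem:thirds} is a form of the trivial estimates of \cite{LMY} and the subcritical estimates of \cite{BH}. Lemma~\ref{lem:avoid} is a version of Dani--Margulis linearization (compare \cite{KM,LMMS}), and the pigeonholing of scales in the closing lemma follows \cite{LMMSW}. The last step follows \cite{Ven,LMWY,BH}.

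Apart from textbook facts on algebraic and arithmetic groups, we quote only the Remez inequality and the spectral gap for congruence quotients.

\section{A Marstrand-type projection theorem}\label{sec:proj}

Let $\E$ be an $n$-dimensional $\F$-algebra which is a product of fields, and put $G_1=\SL_2(\E)$. Let $\sigma_1,\dots,\sigma_n:\E\to\F'$ be its $\F$-algebra homomorphisms to a splitting field. Absolute values on extensions of $\F$ extend that of $\F$. Let $d>0$ be such that a ball of radius $\epsilon$ in $\F$ has measure $\asymp\epsilon^d$, and let $\F_0$ be the closure of $\Q$ in $\F$.

The letter $c$ denotes a small positive constant which may change from line to line. We use the Remez inequality \cite{KM,KT}: if $f$ is the norm of an $\F_0$-polynomial map of bounded degree and $I$ is a ball or a cube in $\F^m$, then
\begin{equation}\label{eq:remez}
\bigl|\{v\in I: f(v)\leq\epsilon\sup\nolimits_If\}\bigr|\ll\epsilon^c|I|.
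\end{equation}

\subsection{Coarse dimension}\label{sec:coarse}
Fix a nonprincipal ultrafilter on $\mathbb N$ and a sequence $N=(N_\nu)$ tending to infinity. We work in the ultrapower of a structure containing all objects of this paper, say $(V_{\omega+\omega},\in)$. Constants name $N$ and countably many other objects given in advance. Thus an element is a sequence of ordinary objects, up to the ultrafilter.

A set is \emph{$C$-definable} if it is cut out by one formula with parameters from the tuple $C$, and \emph{definable} if no parameters are needed. Two elements have the same \emph{type} over $C$ if they lie in the same $C$-definable sets. From logic we need only \L o\'s's theorem and saturation: countably many sets defined with parameters have a common point if any finitely many of them do. Exponents of $N$ are ordinary real numbers, and those called $L,s,t,\eta,\epsilon$ are rational.

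For $W=(W_\nu)$ put $\delta(W)=\lim\log\#W_\nu/(d\log N_\nu)$, and let
\[
\delta(a\mid C)=\inf\{\delta(W): a\in W,\ W\text{ is $C$-definable}\}.
\]
We use this only when $a$ and $C$ lie in definable sets of finite dimension. It depends only on the type of $(a,C)$, decreases when $C$ grows, and behaves like conditional entropy \cite[\S2]{BB}:
\begin{itemize}
\item[(D1)] $\delta(a,b\mid C)=\delta(a\mid C)+\delta(b\mid C,a)$.
\item[(D2)] Given $a,b,C$, there is $a'$ of the same type as $a$ over $C$ with $\delta(a'\mid C,b)=\delta(a\mid C)$.
\end{itemize}
For $\leq$ in (D1), take a set containing $a$ and a family of sets, indexed by its points, whose member at $a$ contains $b$. Discard the points at which the member is too large. For $\geq$, suppose that $(a,b)\in W$ and that the fibre $W_a$ has at least $N^{d\beta}$ elements. The points with this property form a $C$-definable set of size at most $N^{-d\beta}\#W$. Property (D2) follows from saturation, since no $C$-definable set containing $a$ is covered by finitely many sets of dimension less than $\delta(a\mid C)$.

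We say that $C$ \emph{determines} $a$ if $\delta(a\mid C)=0$. We say that $a$ and $b$ are \emph{independent} over $C$ if $\delta(a\mid C,b)=\delta(a\mid C)$. By (D1) this relation is symmetric, and:
\begin{itemize}
\item[(D3)] If $a,b$ are independent over $C$, and $(C,a)$ determines $a_1$ and $a_2$, then $\delta(a_1\mid C,a_2,b)=\delta(a_1\mid C,a_2)$.
\end{itemize}
By (D2) we can form \emph{independent copies} of $a$ over $C$. These have the type of $a$ over $C$, and each is independent over $C$ of the preceding ones.

\subsection{Scales and projections}\label{sec:scales}
Write $O_L$ for a quantity of norm at most $N^{-L+\eta}$ for every $\eta>0$. We call $x$ \emph{bounded} if $x=O_0$, and a \emph{unit} if $x$ and $x^{-1}$ are bounded. We write $x\equiv x'$ if $x-x'=O_L$ for some $L>0$. Modulo $\equiv$, the bounded elements of $\F$ and $\F'$ form fields $\mathbf k$ and $\mathbf k'$.

In $G_1$, and in each normed $\F$-space that occurs below, fix a maximal $N^{-L}$-separated set. Let $[x]_L$ be a nearest point of this set to $x$, and include these rounding maps among the constants. For bounded $x$ put
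\[
\delta_L(x\mid C)=\delta([x]_L\mid C).
\]
If $x=x'+O_L$ and $x'$ is defined from $C$, then $C$ determines $[x]_L$. In particular $[x]_L$, together with the coefficients, determines $[f(x)]_L$ when $f$ is a rational map with bounded coefficients whose denominator at $x$ is a unit. We use this without comment. For bounded $x\in\F^m$ and $L'\leq L$ we have $\delta_L(x)\leq mL$ and $\delta_L(x\mid[x]_{L'})\leq m(L-L')$.

A bounded $\rho=[\rho]_{L_0}\in\F$ is \emph{generic over $C$ at scale $L_0$} if $\delta(\rho\mid C)=L_0$. Then $\delta_L(\rho\mid C)=L$ for all $L\leq L_0$, so $\rho$ is not $\equiv$ to any element of $\F'$ defined from $C$. Consequently differences of independent copies of $\rho$ are units. Also $g_{11}+\rho g_{21}$ is a unit if $g\in G_1$ is bounded and $\rho$ is generic over $g$.

For $g\in G_1$ put
\[
\row(g)=(g_{11},g_{12}),\qquad y(g)=\frac{g_{12}}{g_{11}},\qquad
\pi_\rho(g)=y(u_\rho g)=\frac{g_{12}+\rho g_{22}}{g_{11}+\rho g_{21}}.
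\]
If $g$ is bounded and $\rho_1,\rho_2,\rho_3$ are independent copies of a generic $\rho$ over $g$, then
\begin{equation}\label{eq:three}
\text{the $\rho_m$ and the $[\pi_{\rho_m}(g)]_L$, $m=1,2,3$, determine $[g]_L$.}
\end{equation}
Indeed, if $wg$ has the same data, then $w_{12}+\rho(w_{22}-w_{11})-\rho^2w_{21}=O_L$ at the three points. Hence $w=\pm1+O_L$ in each factor of $G_1$.

The obstructions are described by the maps
\[
J_{ij}(g)=\sigma_j(g)^{-1}\sigma_i(g),\qquad i\neq j.
\]
Their level sets are the cosets $\SL_2(\E')g$, where $\E'$ is the proper subalgebra $\{\sigma_i=\sigma_j\}$. In particular $J_{ij}$ is left invariant under $\SL_2(\F)$.

\begin{thm}\label{thm:proj}
Let $g=[g]_1\in G_1$ be bounded, let $\rho$ be generic over $g$ at scale $1$, and put $y=\pi_\rho(g)$. Suppose that $h<n$ and that
\begin{itemize}
\item[(a)] $\delta_L(g)\geq3hL$ for all $0<L\leq1$;
\item[(b)] $\delta_L(\sigma_i(y)\mid\rho)>0$ for all $i$ and all $0<L\leq1$;
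\item[(c)] $\delta_1(y\mid\rho)\leq h$.
\end{itemize}
Then $\delta_\epsilon(J_{ij}(g))=0$ for some $i\neq j$ and some $0<\epsilon\leq1$.
\end{thm}

The proof rests on the following linear statement.

\begin{lemma}\label{lem:linear}
Let $a=[a]_1$ and $b=[b]_1$ be bounded elements of $\E$, independent over $C$, with $\delta(a\mid C)=\delta(b\mid C)=h>0$. Let $\lambda$ be generic over $(C,a,b)$ at scale $1$. Suppose that
\[
\delta_L(b\mid C)\geq hL\quad(0<L\leq1),\qquad\delta_1(a+\lambda b\mid C,\lambda)\leq h.
\]
Then $h$ is an integer, and there is a tuple $e=(b_0,\dots,b_h)$ of bounded elements of $\E$, independent of $(a,b)$ over $C$, with the following properties. The $b_l-b_0$ are linearly independent over $\mathbf k$, and
\[
b\equiv b_0+\textstyle\sum_{l=1}^hv_l(b_l-b_0)\quad\text{for some bounded $v\in\F^h$.}
\]
\end{lemma}

\begin{proof}
Put $w=[a+\lambda b]_1$, so that $\delta(a,b\mid C,\lambda,w)\geq h$. Let $(a',b_0)$ be a copy of $(a,b)$ over $(C,\lambda,w)$ which is independent of $(a,b)$. Then
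\[
a'=a+\lambda(b-b_0)+O_1,\qquad\delta(a,b,\lambda,a',b_0\mid C)\geq3h+1.
\]
Since $a'$ is determined by the other four entries, $a,b,b_0,\lambda$ are independent over $C$. Hence $\delta_L(b\mid C,b_0)\geq hL>0$ for all $0<L\leq 1$, and so $b-b_0\not\equiv0$.

It follows that $(a,a',b,b_0)$ determines $\lambda$. This tuple therefore has dimension at least $3h+1$ over $C$, and $\delta(a\mid C,a',b,b_0)\geq1$. Now $a\wedge(b-b_0)=a'\wedge(b-b_0)+O_1$ in $\bigwedge^2_\F\E$, so (D1) gives
\begin{equation}\label{eq:line}
\delta_1\bigl(a\wedge(b-b_0)\mid C,b,b_0\bigr)\leq h-1.
\end{equation}

Take independent copies $b_1,\dots,b_{n+1}$ of $b$ over $(C,a,b_0)$. Then $a,b_0,\dots,b_{n+1}$ are independent over $C$. Let $m$ be maximal such that $b_1-b_0,\dots,b_m-b_0$ are linearly independent over $\mathbf k$, and put $e=(b_0,\dots,b_m)$. Complete these vectors by standard basis vectors to a basis whose determinant is a unit. Let $a^1,\dots,a^n$ be the coordinates of $a$ in this basis, rounded at scale $1$.

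For $l\leq m$, the inequality \eqref{eq:line} for $b_l$ says that the coordinates other than $a^l$ have dimension at most $h-1$ over $(C,e)$. So $a^l$ has dimension at least $1$ over $(C,e)$ and the other coordinates. By (D1), $h=\delta(a\mid C,e)\geq m$.

On the other hand, $b_{m+1}$ lies modulo $\equiv$ on the affine $m$-plane through $e$. For small $L$ this gives $hL\leq\delta_L(b_{m+1}\mid C,e)\leq mL$. Thus $m=h$, and the conclusion holds for $(a,b_{m+1})$. This pair has the type of $(a,b)$ over $C$, so by saturation the conclusion holds for $(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Note that $h>0$ by (b) and (c). Take independent copies $\rho_1,\dots,\rho_4$ of $\rho$ over $g$. Put $P=(\rho_1,\rho_2,\rho_3)$ and $y_m=[\pi_{\rho_m}(g)]_1$. By (D3), $\delta_L(y_m\mid P)=\delta_L(y\mid\rho)$ for $m\leq3$. By (a) and \eqref{eq:three},
\[
3hL\leq\delta_L(g\mid P)\leq\delta_L(y_1,y_2,y_3\mid P)\leq3\delta_L(y\mid\rho).
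\]
With (c), this shows that $y_1,y_2,y_3$ are independent over $P$, each of dimension $h$, and that $\delta_L(y_m\mid P)\geq hL$.

\emph{Sending $y_3$ to infinity.} With $\mu=g_{11}+\rho_3g_{21}$ we have
\[
\frac1{\pi_\rho(g)-\pi_{\rho_3}(g)}=\frac{\mu\,(g_{11}+\rho g_{21})}{\rho-\rho_3}=\mu g_{21}+\frac{\mu^2}{\rho-\rho_3}.
\]
So the differences of the $y_m$ are units, and the left side is an affine function of $1/(\rho-\rho_3)$. Put $C=(P,y_3)$, and let $a,b,\lambda$ be the roundings at scale $1$ of
\[
\frac1{y_1-y_3},\qquad\frac1{y_2-y_3},\qquad\frac{(\rho_1-\rho_4)(\rho_2-\rho_3)}{(\rho_1-\rho_3)(\rho_4-\rho_2)}.
\]
Then $a+\lambda b=(1+\lambda)/(y_4-y_3)+O_1$. Over $P$, the elements $\lambda$ and $\rho_4$ determine each other. Hence $\lambda$ is generic over $(C,a,b)$, and $\delta_1(a+\lambda b\mid C,\lambda)\leq\delta(y_4\mid\rho_4)\leq h$. Lemma~\ref{lem:linear} provides $e=(b_0,\dots,b_h)$ and $v\in\F^h$. Put
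\[
\ell_i(z)=\sigma_i\Bigl(a-b_0-\sum_lz_l(b_l-b_0)\Bigr),\qquad z\in\F^h,
\]
so that $\ell_i(v)\equiv\sigma_i(a-b)$.

No $\ell_i$ is constant over $\mathbf k'$. Otherwise $\sigma_i(b)\equiv\sigma_i(b_0)$, and $(y_3,e)$ determines $[\sigma_i(y_2)]_L$ for small $L$. This contradicts (b), because $y_2$ is independent of $(y_3,e)$ over $P$.

\emph{Sending $y_1$ to infinity.} Exchange the roles of $y_1$ and $y_3$. Lemma~\ref{lem:linear} now puts
\[
\frac1{y_2-y_1}\equiv\frac{a^2}{a-b}-a
\]
on an affine $h$-plane through a tuple $e^*$. Since $h<n$, this plane lies in a hyperplane. The $\sigma_i$ form a basis of the linear forms on $\E\otimes_\F\F'$, and the $\sigma_i(a)$ are units. We therefore obtain a relation
\begin{equation}\label{eq:poles}
\sum_{i=1}^n\frac{c_i}{\ell_i(v)}\equiv c_0,
\end{equation}
where $c_0,\dots,c_n\in\F'$ are bounded and defined from $(a,e^*)$, and $c_1,\dots,c_n$ are not all $\equiv0$.

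Each of $e$ and $e^*$ is independent of $y_2$ over $(P,y_1,y_3)$. Replace $e^*$ by a copy over $(P,y_1,y_2,y_3)$ which is independent of $e$. Then $y_2$ is independent of $C^*=(P,y_1,y_3,e,e^*)$ over $P$. Hence, for small $L$,
\[
\delta_L(v\mid C^*)\geq\delta_L(b\mid C^*)\geq hL.
\]

\emph{Comparing poles.} The polynomial $p=\sum_ic_i\prod_{j\neq i}\ell_j-c_0\prod_j\ell_j$ is defined from $C^*$, and $p(v)\equiv0$ by \eqref{eq:poles}. Suppose that one of its coefficients is a unit. Let $L$ be small. By \eqref{eq:remez}, the $N^{-L}$-neighbourhood of $\{|z|\leq N^\eta,\ |p(z)|\leq N^{-L}\}$ has measure at most $N^{-cL+O(\eta)}$. This gives $\delta_L(v\mid C^*)<hL$, a contradiction. So $p=0$ in $\mathbf k'[z]$.

Choose $i\geq1$ with $c_i\not\equiv0$. Then $\ell_i$ divides $\prod_{j\neq i}\ell_j$ in $\mathbf k'[z]$, so $\ell_i\equiv\theta\ell_j$ for some $j\neq i$ and some unit $\theta$. We may take for $\theta$ a ratio of coefficients of the linear parts, and then it is defined from $e$. Put $\theta'=\sigma_i(b_0)-\theta\sigma_j(b_0)$. Evaluating at $0$ and at $v$ gives
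\[
\sigma_i(a)\equiv\theta\sigma_j(a)+\theta',\qquad\sigma_i(b)\equiv\theta\sigma_j(b)+\theta'.
\]
Over $\mathbf k'$, the M\"obius map
\[
\sigma_j(y_3)+\frac1z\longmapsto\sigma_i(y_3)+\frac1{\theta z+\theta'}
\]
therefore sends $\sigma_j(y_m)$ to $\sigma_i(y_m)$ for $m=1,2,3$. So does $J=J_{ij}(g)$, acting on the right. The three points are distinct, so the two maps agree. As $\det J=1$, we get $\delta_\epsilon(J\mid y_3,e)=0$ for some $0<\epsilon\leq1$.

It remains to remove the parameters, using (D3). The tuple $e$ is independent of $(y_1,y_2)$ over $(P,y_3)$, and $(\rho_1,\rho_2)$ is independent of $(g,\rho_3)$. Hence $(\rho_3,y_3)$ determines $[J]_\epsilon$. By equality of types, so does $(\rho_1,y_1)$. Since $y_1$ and $y_3$ are independent over $P$, it follows that $\delta_\epsilon(J\mid P)=0$. Finally $P$ is independent of $g$, so $\delta_\epsilon(J)=0$.
\end{proof}

We also need two estimates which hold whether or not there are obstructions. Call a bounded $g\in G_1$ \emph{spread at scale $L_0$} if
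\[
g=u_\rho g'+O_{L_0},
\]
where $g'=[g']_{L_0}\in G_1$ is bounded, and $\rho$ is generic at scale $L_0$ both over $g'$ and over $[g]_{L_0}$. Then $g_{11}$ is a unit. Over $\rho$, the points $[g]_L$ and $[g']_L$ determine each other, so $\delta_L(g)=\delta_L(g')$ for $L\leq L_0$.

\begin{lemma}\label{lem:thirds}
If $0<s\leq L/2$ and $g$ is spread at scale $L+s$, then
\begin{align}
\delta_{L+s}\bigl(y(g)\mid[g]_L\bigr)&\geq\tfrac13\bigl(\delta_{L+s}(g)-\delta_L(g)\bigr),\label{eq:third1}\\
\delta_L\bigl(g\mid[g]_{L-s},[\row g]_L\bigr)&\leq\tfrac13\bigl(\delta_L(g)-\delta_{L-s}(g)\bigr).\label{eq:third2}
\end{align}
\end{lemma}

\begin{proof}
Let $P=(\rho_1,\rho_2,\rho_3)$ consist of independent copies of $\rho$ over $g'$. By (D3) and equality of types, for each $m=1,2,3$ the two left sides equal
\[
\delta_{L+s}\bigl(\pi_{\rho_m}(g')\mid[g']_L,P\bigr)\quad\text{and}\quad
\delta_L\bigl(g'\mid[g']_{L-s},[(1,\rho_m)g']_L,P\bigr).
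\]
Summing the first over $m$ and using \eqref{eq:three} gives \eqref{eq:third1}.

For the second, write $g'=(1+\xi)[g']_{L-s}$. Then $\xi=O_{L-s}$ and $\operatorname{tr}\xi=-\det\xi=O_L$. The matrices $n_m=\binom{-\rho_m}{1}(1,\rho_m)$ form a basis of $\mathfrak{sl}_2$ whose determinant is a unit. So $\xi=\sum\xi_mn_m+O_L$ with bounded $\xi_m\in\E$.

Work over $([g']_{L-s},P)$. Since $(1,\rho_m)n_l=(\rho_m-\rho_l)(1,\rho_l)$, knowing $[(1,\rho_m)g']_L$ is equivalent to knowing the two $[\xi_l]_L$ with $l\neq m$. The second quantity is thus the dimension of $[\xi_m]_L$ given the other two. By (D1), the sum over $m$ is at most the dimension of the triple, which is $\delta_L(g')-\delta_{L-s}(g')$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The ultrapower appears only in the proof of Proposition~\ref{prop:dim}. Everywhere else, symbols denote ordinary objects. Implied constants depend on $X$ and $H$.

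\subsection{Notation and reductions}\label{sec:setup}
The restriction of scalars of $\mathbf G$ to $\Q$ is the norm one group of $D=\prod D_i$, where $D_i$ is a quaternion algebra over a number field $Z_i$. So $G$ is a product of norm one groups of completions of the $D_i$. The map from $H$ to such a factor is either trivial or, after identifying the factor with $\SL_2(Z_{i,w})$, induced by a continuous embedding $\F\to Z_{i,w}$ \cite{BT}. Hence
\[
G=G_1\times G_2,\qquad H=\SL_2(\F)\subset G_1=\SL_2(\E),
\]
with $\E$ as in \S\ref{sec:proj}. The functions and roundings of \S\ref{sec:proj} are applied to elements of $G$ through their $G_1$-components. The $\sigma_i$ give ring homomorphisms $D\to\Mat_2(\F')$.

Let $\Sigma$ be the set of places of $\Q$ below $S$. Norms on vector spaces over $\Q_\Sigma$ are maxima over the places, scaled so that $|g|\geq2$ on $G$. We have $|g^{-1}|\asymp|g|$. Put $X(Q)=\{g\Gamma:|g|\leq Q\}$. By reduction theory, $x_0=g_0\Gamma$ with $|g_0|\ll\inj(x_0)^{-O(1)}$.

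Let $G^\flat$ be the closure of $G_1\Gamma$. If $G^\flat\neq G$, then the orbit of $x_0$ under $g_0G^\flat g_0^{-1}$ is proper and periodic, of volume at most $|g_0|^{O(1)}$. So part (2) holds. We may therefore assume that $G_1\Gamma$ is dense. Then every $D_i$ has a place in $G_1$, and $H$ is ergodic on $X$ by Mautner's lemma.

Moreover, $H$ has no almost invariant vectors in $L^2_0(X)$. For $X_0=G/\Gamma_0$, with $\Gamma_0$ the norm one group of an $S$-order, this is the classical spectral gap coming from the bounds towards the Ramanujan conjecture; see \cite{GMO}. To pass to $X$, let $m=[\Gamma_0:\Gamma\cap\Gamma_0]$. Almost invariant unit vectors in $L^2_0(X)$ would tend weakly to zero, so we could choose nearly invariant and nearly orthonormal $f_0,\dots,f_m$. View them as sections of a Hermitian bundle of rank $m$ over $X_0$. The pointwise norms of $f_i+\omega f_j$, where $\omega^4=1$, are nearly invariant functions on $X_0$, hence nearly constant in $L^2$. By polarization, the pointwise Gram matrix of the $f_i$ is close in $L^1$ to the identity matrix. This is impossible in rank $m$.

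By the classification of the unitary dual of $\SL_2(\F)$, it follows that
\[
|\langle u_r\varphi,\varphi\rangle|\ll\mathcal S(\varphi)^2(1+|r|)^{-c}
\]
for $\varphi\in C_c^\infty(X)+\mathbb C$ of mean zero. Here $\mathcal S$ is a Sobolev norm of high order, as in \cite{Ven}, which also dominates the supremum and the Lipschitz constant. Put $\mathsf P_s\varphi(x)=\int_B\varphi(a_su_rx)\,dr$. Expanding the square gives $c_0>0$ with
\begin{equation}\label{eq:gap}
\Bigl\|\mathsf P_s\varphi-\int\varphi\,dm_X\Bigr\|_2^2\ll\mathcal S(\varphi)^2q^{-2c_0s}.
\end{equation}

Fix a maximal $\mathbb Z[1/\Sigma]$-order $\mathcal O\subset D$. We pass to a subgroup of finite index in $\Gamma$, and multiply $G_2$ by compact open subgroups at the missing places above $\Sigma$. We may then assume that $G$ is open in the norm one group of $D\otimes\Q_\Sigma$, and that $\Gamma$ has finite index in $G\cap\mathcal O$. This replaces $X$ by a compact extension. We use only test functions pulled back from the original space, so \eqref{eq:gap} persists. The periodic orbits constructed below have positive codimension at infinity, so they project to proper periodic orbits.

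Let $I=B$ if $\F$ is nonarchimedean, and let $I$ be the cube $[-1,1]^{[\F:\mathbb R]}\supset B$ otherwise. It has the usual nested partitions into dyadic cubes, which are balls in the first case. We record three facts.

First, let $\mathcal E\subset I$ be a Borel set and $0<|\beta|\leq1$. Then
\begin{equation}\label{eq:density}
\bigl|\bigl\{r\in\mathcal E:|\{\rho\in B:r+\beta\rho\in\mathcal E\}|\leq\epsilon\bigr\}\bigr|\ll\epsilon.
\end{equation}
Indeed, partition $I$ into cubes of diameter at most $|\beta|$ and measure $\gg|\beta|^d$. In a cube containing such an $r$, the set $\mathcal E$ has relative measure $\ll\epsilon$.

Second, let $f$ be as in \eqref{eq:remez}, or a product of boundedly many fixed positive powers of such functions; \eqref{eq:remez} holds for these too. Suppose that $\sup_If>1$, and let $I'$ be a maximal dyadic cube on which $f\leq1$. Applying \eqref{eq:remez} to the parent of $I'$ shows that $\sup_{I'}f\gg1$, so
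\begin{equation}\label{eq:cubes}
|\{r\in I':f(r)\leq\epsilon\}|\ll\epsilon^c|I'|.
\end{equation}

Third, we have quantitative nondivergence \cite{KM,KT}: there is $C_0$ such that
\begin{equation}\label{eq:nondiv}
|\{r\in I:a_\tau u_rg\Gamma\notin X(Q)\}|\ll Q^{-c}\quad\text{whenever }|g|^{C_0}\leq q^{2\tau}.
\end{equation}
We recall the proof. Only the factors $D_i=\Mat_2(Z_i)$ matter. For a line $Z_iv\subset Z_i^2$, let $f_v(r)$ be the product over all places of the normalized norms of $a_\tau u_rgv$. Scale it by a constant so that $f_vf_{v'}>1$ for distinct lines. By reduction theory, for large $Q$ the point lies in $X(Q)$ if all $f_v(r)\geq Q^{-c}$. Since $D_i$ has a place in $G_1$, we have $\sup_If_v\gg q^{c\tau}|g|^{-O(1)}$, which exceeds $1$ if $C_0$ is large. For fixed $i$, the maximal cubes belonging to different lines are disjoint. Summing \eqref{eq:cubes} gives \eqref{eq:nondiv}.

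\subsection{Periodic orbits and a closing lemma}
Let $G$ act by conjugation on the exterior algebra $V=\bigwedge_\Q D\otimes\Q_\Sigma$. Let $\Lambda=\bigwedge\mathcal O$, and let $\Lambda^*$ be the set of vectors in $\Lambda$ which are not fixed by $G$. A ball of radius $Q$ contains $\ll Q^{O(1)}$ points of $\Lambda$, and likewise of $\Gamma$.

Write $v=v^H+v^\perp$, where $v^H$ is fixed by $H$ and $v^\perp$ lies in the $H$-invariant complement of the fixed vectors. Every nontrivial constituent of $V$ under $H$ has highest weight at least $2$, and the $u_r$-orbit of a nonzero vector in it has a nonzero highest weight component. Therefore
\begin{equation}\label{eq:expand}
\sup_{r\in B}|a_tu_rv^\perp|\gg q^{2t}|v^\perp|\qquad(t\geq0).
\end{equation}

For $Q\geq1$, call $x$ \emph{$(\tau,Q)$-Diophantine} if $x=g\Gamma$ with $|g|^{C_0}Q\leq q^{2\tau}$, and no $v\in g\Lambda^*$ satisfies
\[
|v|\leq Q\quad\text{and}\quad|v^\perp|\leq Qq^{-2\tau}.
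\]
Such a point is also $(\tau-m,Q')$-Diophantine for $m\geq0$ and $1\leq Q'\leq Qq^{-2m}$.

\begin{lemma}\label{lem:periodic}
There is $C_1$ such that, if $A$ is large and part (2) of Theorem~\ref{thm:main} fails, then $x_0$ is $(T,q^{R/C_1})$-Diophantine.
\end{lemma}

\begin{proof}
Put $Q=q^{R/C_1}$. The exponents $O(1)$ below do not depend on $C_1$. If $A$ is large, then $|g_0|\leq Q$ and $|g_0|^{C_0}Q\leq q^{2T}$. Suppose that $v=g_0v_0$, with $v_0\in\Lambda^*$, satisfies $|v|\leq Q$ and $|v^\perp|\leq\epsilon:=Qq^{-2T}$. We move $v$ to an $H$-fixed vector by Newton's method.

Let $\mathfrak g\supset\mathfrak h$ be the $\F_0$-Lie algebras of $G$ and $H$ at the place of $\F_0$. The map $Y\mapsto Yv_0$ on $\mathfrak g$ has a rational matrix of height $Q^{O(1)}$. By Cramer's rule, every vector in its image has a preimage which is longer by a factor of at most $Q^{O(1)}$. The same then holds for $v$, and for its translates by elements of $G$ near the identity.

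For $W$ in a fixed basis of $\mathfrak h$ we have $|Wv|\ll\epsilon$. So $Wv=Yv$ for some $Y\in\mathfrak g$ with $|Y|\leq Q^{O(1)}\epsilon$. Using $W(Yv)=[W,Y]v+Y(Wv)$, we see by induction that each fixed nonconstant monomial in $\mathfrak h$ sends $v$ to a vector
\[
Yv+O(Q^{O(1)}\epsilon^2),\qquad|Y|\leq Q^{O(1)}\epsilon.
\]
The projection $v\mapsto v^\perp$ is a polynomial without constant term in the Casimir element of $\mathfrak h$. So $v^\perp$ has this form, and $|(\exp(-Y)v)^\perp|\leq Q^{O(1)}\epsilon^2$. As $T\geq AR$, iteration converges. It gives $g\in G$, within $Q^{O(1)}\epsilon$ of the identity, such that $H$ fixes $gv$. Put $x=gx_0$, and let $M$ be the stabilizer of $gv$ in $G$.

The algebraic stabilizer $\mathbf M$ of $v_0$ is a proper $\Q$-subgroup containing a conjugate of $H$. It therefore projects onto one absolutely simple factor belonging to each $D_i$. By Galois conjugation it projects onto all absolutely simple factors. So its radical is trivial, and $Mx$ is periodic by the theorem of Borel and Harish-Chandra in its $S$-arithmetic form \cite{Bor}.

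By \eqref{eq:nondiv} and $H$-invariance, $X(Q_0)$ carries at least half of the measure of $Mx$, for a constant $Q_0$. If $|\tilde g|\leq Q_0$ and $\tilde g\Gamma\in Mx$, then $\tilde g^{-1}gv$ is a vector of $\Lambda$ of norm $\ll Q$. This vector determines the coset $M\tilde g$. So half of $Mx$ is covered by $Q^{O(1)}$ sets $(M\cap\Omega)z$, where $\Omega$ is a fixed compact set. This covering descends to the original space $X$, and gives $\vol(Mx)\leq Q^{O(1)}$. (The same bound holds for the volume induced by the metric, since $\mathbf M$ has bounded degree.) If $C_1$ is large, part (2) holds.
\end{proof}

\begin{lemma}\label{lem:avoid}
There is $C_2$ with the following property. Let $Q$ be large, and let $x=g\Gamma$ be $(\tau,Q^2)$-Diophantine. The set of $r\in I$ for which $a_\tau u_rg\Lambda^*$ contains a vector $w$ with $|w|\leq Q$ and $|w^\perp|\leq Q^{-C_2}$ has measure $\ll Q^{-c}$.
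\end{lemma}

\begin{proof}
Only vectors $v\in g\Lambda^*$ with $|v^H|\ll Q$ matter. For these put $f_v(r)=|a_\tau u_rv^\perp|$. By \eqref{eq:expand} and the Diophantine condition, $\sup_If_v>1$. Let $\Omega$ be the set of $r\in I$ with $a_\tau u_rx\notin X(Q)$, so that $|\Omega|\ll Q^{-c}$. For $r\notin\Omega$, at most $Q^{O(1)}$ of these vectors have $f_v(r)\leq1$.

Consider all pairs $(v,I')$, where $I'$ is a maximal dyadic cube on which $f_v\leq1$. The cubes which lie more than half in $\Omega$ have a union of measure at most $2|\Omega|$. The other pairs satisfy
\[
\sum|I'|\leq2\sum|I'\setminus\Omega|\leq Q^{O(1)}.
\]
By \eqref{eq:cubes} they contribute $\ll Q^{O(1)-cC_2}$, which suffices if $C_2$ is large.
\end{proof}

\begin{prop}[Closing lemma]\label{prop:closing}
There is $c_1>0$ with the following property. Let $N$ be large, let $x$ be $(\tau,N)$-Diophantine, let $i\neq j$, and let $J\in\Mat_2(\F')$. Let $\mathcal E$ be the set of $r\in I$ such that $a_\tau u_rx=g\Gamma$ for some $g$ with
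\[
|g|\leq N^{c_1}\quad\text{and}\quad|J_{ij}(g)-J|\leq N^{-1}.
\]
Then $|\mathcal E|\leq N^{-c_1}$.
\end{prop}

\begin{proof}
Let $K$ be a large constant; the exponents $O(1)$ below do not depend on it. Put $c_1=K^{-\dim D-2}$ and $Q=N^{c_1}$, and let $N_l=Q^{K^l}$ for $1\leq l\leq\dim D+1$. For $r\in\mathcal E$ put
\[
\mathcal R_l=\{s\in\F:|s|\leq N_l,\ r+\varpi^{2\tau}s\in\mathcal E\}.
\]
By \eqref{eq:density}, we may remove from $\mathcal E$ a set of measure $\ll Q^{-2}$ so that, for the remaining $r$, each $\mathcal R_l$ has measure $\gg Q^{-2}N_l^d$.

Fix such an $r$, with lift $g$. For $s\in\mathcal R_l$, let $g_s$ be a lift of $u_sg\Gamma$ as in the definition of $\mathcal E$. Then
\[
\gamma_s=g_s^{-1}u_sg\in\Gamma
\]
has norm $\ll Q^2N_l$, and norm $\ll Q^2$ away from the place of $\F_0$. Let $\mathcal B_l\subset D$ be the $\Q$-algebra generated by these $\gamma_s$. It is spanned by words of length at most $\dim D$, which have norm at most $N_l^{O(1)}$. The algebras increase with $l$, so $\mathcal B_l=\mathcal B_{l+1}$ for some $l\leq\dim D$. Fix this $l$.

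\emph{The algebra $\mathcal B_l$ is proper.} Put $J_0=J_{ij}(g)$. Since $J_{ij}(u_sg)=J_0$, we have $J_{ij}(g_s)\sigma_i(\gamma_s)=\sigma_j(\gamma_s)J_0$. Hence each of the above words $\zeta$ satisfies
\[
|J_0\sigma_i(\zeta)-\sigma_j(\zeta)J_0|\leq N_l^{O(1)}/N.
\]
If $\mathcal B_l=D$, then by Cramer's rule the same holds for any fixed $\zeta\in D$. The centre of $D$ spans $\E$ over $\F_0$, so we can take $\zeta$ central with $\sigma_i(\zeta)\neq\sigma_j(\zeta)$. The left side is then $\gg1$, which is impossible for large $K$.

\emph{It is not $G$-invariant.} Some $s\in\mathcal R_1$ has $|s|\geq N_1Q^{-O(1)}$. Then $\gamma_s$ is large in every factor of $G_1$, so it is noncentral in every $D_i$. The trace zero parts of the $D_i$ are nontrivial, irreducible and pairwise nonisomorphic as representations over $\Q$. If $\mathcal B_l$ were invariant it would contain all of them, and they generate $D$.

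Let $v$ be the wedge of a basis of $\mathcal B_l$ consisting of words as above. We have shown that $v\in\Lambda^*$ and $|v|\leq N_l^{O(1)}$.

\emph{The vector $gv$ is nearly fixed.} For $s\in\mathcal R_{l+1}$ we have $\gamma_s\in\mathcal B_l$. So $\gamma_sv=\chi_sv$, where $\chi_s\in\mathbb Z[1/\Sigma]^\times$ is the determinant of conjugation by $\gamma_s$ on $\mathcal B_l$. Away from the place of $\F_0$ we have $|\chi_s|^{\pm1}\leq Q^{O(1)}$. By the product formula this holds at every place. Thus
\[
|u_sgv|=|g_s\gamma_sv|\leq N_l^{O(1)}
\]
for $s\in\mathcal R_{l+1}$. By \eqref{eq:remez}, such a bound holds for all $|s|\leq N_{l+1}$.

Let $m$ be maximal with $q^{2m}\leq N_{l+1}$, and put $w=a_{-m}gv$. Then $|a_mu_\rho w|\leq N_l^{O(1)}$ for all $\rho\in B$. By \eqref{eq:expand} there is a constant $C_3$, independent of $K$, with
\[
|w|\leq N_l^{C_3},\qquad|w^\perp|\leq N_l^{C_3}/N_{l+1}.
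\]
Note that $a_{-m}g$ is a lift of $a_{\tau-m}u_rx$. If $K$ is large, $r$ therefore belongs to the exceptional set of Lemma~\ref{lem:avoid} for the time $\tau-m$ and the parameter $N_l^{C_3}$. That set has measure $\ll Q^{-2}$. Summing over $l$ gives $|\mathcal E|\ll Q^{-2}$.
\end{proof}

\subsection{Least dimension and obstructions}
For $x\in X$ and a finite set $\Theta\subset G_1$, let $\mathcal E_\tau(\Theta,b,Q)$ be the set of $r\in I$ such that $a_\tau u_rx$ has a lift of norm at most $Q$ whose $G_1$-component is within distance $b$ of $\Theta$. The next proposition says that Diophantine orbits have nearly full dimension along $G_1$.

\begin{prop}\label{prop:dim}
For every $\beta<3n$ there is $\epsilon>0$ with the following property. If $N\geq1/\epsilon$, if $x$ is $(\tau,N^{1/\epsilon})$-Diophantine, and if $\#\Theta\leq N^{d\beta}$, then
\[
|\mathcal E_\tau(\Theta,N^{-1},N^\epsilon)|\leq N^{-\epsilon}.
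\]
\end{prop}

\begin{proof}
Let $3h$ be the infimum of the $\beta\geq0$ for which no $\epsilon$ works, and suppose that $h<n$. For each $\nu\in\mathbb N$ choose a counterexample with $\beta=3h+1/\nu$ and $\epsilon=1/\nu$. Pass to the ultrapower of \S\ref{sec:coarse}, with constants naming the sequences $N,x,\tau,\Theta,\epsilon$. Then $\delta(\Theta)\leq3h$, and the exceptional set has measure at least $N^{-\eta}$ for every $\eta>0$. By saturation it contains a \emph{typical} point $r$. This means that $r$ lies in no definable Borel set of measure at most $N^{-\eta}$, for any $\eta>0$.

For $t\geq0$ put $\tau_t=\tau-\lfloor\frac t2\log_qN\rfloor$. Then $x$ is $(\tau_t,N^K)$-Diophantine for every ordinary $K>0$. By \eqref{eq:nondiv} and typicality, the point $a_{\tau_t}u_rx$ has a bounded lift $g(t)$.

Two lifts of norm at most $N^\eta$ of one point differ by one of $N^{O(\eta)}$ elements of $\Gamma$. Hence, if $\Theta'$ is definable and $g$ is a bounded lift of $a_{\tau_t}u_{r'}x$, then
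\begin{equation}\label{eq:lifts}
r'\in\mathcal E_{\tau_t}(\Theta',N^{-L},N^\eta)\quad\Longrightarrow\quad\delta_L(g)\leq\delta(\Theta')+O(\eta).
\end{equation}

\smallskip
\emph{Step 1: minimality.} We claim that
\begin{equation}\label{eq:minimal}
\delta_1(g(0))\leq3h,\qquad\delta_L(g(t))\geq3hL\quad(t\geq0,\ L>0).
\end{equation}
The first bound follows from \eqref{eq:lifts}. If the second fails, then $[g(t)]_L$ lies in a definable set $\Theta'$ with $\#\Theta'\leq N^{d\beta L}$ for some $\beta<3h$. For each $\eta>0$, the set $\mathcal E_{\tau_t}(\Theta',N^{-L},N^{L\eta})$ contains $r$, so its measure exceeds $N^{-L\eta}$. By \L o\'s's theorem this yields a counterexample for $\beta$ and $\eta$, with $N^L$ in place of $N$. That contradicts the choice of $h$.

\smallskip
\emph{Step 2: $g=g(t)$ is spread at every scale $L$.} Choose definable sets $\Theta_1\supset\Theta_2\supset\cdots$ containing $[g]_L$, with $\delta(\Theta_k)\to\delta_L(g)$. By \eqref{eq:density} and typicality, each of the decreasing sets
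\[
\{\rho\in B:r-\varpi^{2\tau_t}\rho\in\mathcal E_{\tau_t}(\Theta_k,N^{-L},N^{1/k})\}
\]
has measure at least $N^{-\eta}$ for every $\eta>0$. By saturation they have a common point $\rho^*$ such that $\rho=[\rho^*]_L$ is generic over $[g]_L$.

Put $g'=[u_{-\rho^*}g]_L$, so that $g=u_\rho g'+O_L$. By \eqref{eq:lifts}, $\delta(g')\leq\delta_L(g)$. On the other hand,
\[
\delta(g',\rho)=\delta([g]_L,\rho)=\delta_L(g)+L.
\]
Hence $\rho$ is also generic over $g'$.

\smallskip
\emph{Step 3: going back in time.} Let $0<s\leq L/2$ and put $g=g(t+s)$. Write $g(t)=a_mg\gamma$ with $\gamma\in\Gamma$ and $m=\tau_t-\tau_{t+s}$, so that $q^{2m}\asymp N^s$. We claim that
\begin{equation}\label{eq:cell}
[g(t)]_L\quad\text{determines}\quad\gamma,\quad[g]_{L-s},\quad[\row g]_L,\quad[y(g)]_{L+s}.
\end{equation}
Put $g^*=a_{-m}[g(t)]_L\gamma^{-1}$. Its $G_2$-component is bounded, and in $G_1$ we have
\[
g=\begin{pmatrix}1+O_L&O_{L+s}\\O_{L-s}&1+O_L\end{pmatrix}g^*.
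\]
So $g^*$ is bounded. If $\tilde\gamma\in\Gamma$ satisfies $|a_{-m}[g(t)]_L\tilde\gamma^{-1}|\leq N^\eta$, then $|\gamma\tilde\gamma^{-1}|\leq N^{O(\eta)}$. Thus $\gamma$ is determined. The rest of \eqref{eq:cell} can be read from the display.

By \eqref{eq:cell}, (D1) and Lemma~\ref{lem:thirds},
\begin{align*}
\delta_L(g(t))&\geq\delta\bigl([g]_{L-s},[\row g]_L\bigr)+\delta_{L+s}\bigl(y(g)\mid[g]_L\bigr)\\
&\geq\tfrac13\bigl(\delta_{L-s}(g)+\delta_L(g)+\delta_{L+s}(g)\bigr).
\end{align*}

\smallskip
\emph{Step 4: the minimum principle.} By \eqref{eq:minimal}, the function
\[
\Phi(t,L)=\delta_L(g(t))-3hL
\]
is nonnegative and vanishes at $(0,1)$. By Step 3, $\Phi(t,L)$ is at least the average of $\Phi$ at $(t+s,L-s)$, $(t+s,L)$ and $(t+s,L+s)$. Take $s=L/2$. If $\Phi$ vanishes at $(t,L)$, it therefore vanishes at $(t+L/2,L/2)$ and at $(t+L/2,L)$.

Fix $L=2^{-k}$ and $s=L/2$. The first implication gives $\Phi(1-L,L)=0$. The second then gives $\Phi(t,L)=0$ for $t=1,1+s,\dots,2$. For these $t<2$, we get from \eqref{eq:cell}, \eqref{eq:third2} and \eqref{eq:minimal} that
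\[
\delta_L\bigl(g(t+s)\mid[g(t)]_L\bigr)\leq\tfrac13\bigl(3hL-3h(L-s)\bigr)=hs.
\]
So the list $[g(1)]_L,[g(1+s)]_L,\dots,[g(2)]_L$ has dimension at most $3hL+h$.

Write $g(1)=a_mg(2)\gamma$ with $m=\tau_1-\tau_2$. This $\gamma$ does not depend on $L$. It is the product of the elements of $\Gamma$ in \eqref{eq:cell}, so the list determines it. Letting $k\to\infty$ gives $\delta(\gamma)\leq h$.

Put $y=y(g(2))$. Since $q^{2m}\asymp N$, the first row of $g(2)\gamma=a_{-m}g(1)$ is $O_{1/2}$. Thus $(1,y)\gamma=O_{1/2}$. In each factor of $G_1$, the matrix $\gamma$ has norm at least $N^{1/2-\eta}$ for every $\eta>0$, and hence so does its second row. In each factor we therefore have $y=-\gamma_{1l}/\gamma_{2l}+O_1$ for $l=1$ or $l=2$. So $\gamma$ determines $[y]_1$, and
\begin{equation}\label{eq:small}
\delta_1(y)\leq h.
\end{equation}

\smallskip
\emph{Step 5: the obstruction.} By Step 2 at scale $1$, we may write $g(2)=u_\rho g'+O_1$. Then $y=\pi_\rho(g')+O_1$. We apply Theorem~\ref{thm:proj} to $(g',\rho)$. Condition (a) is \eqref{eq:minimal}, and (c) follows from \eqref{eq:small}. For (b), recall that $\rho$ is independent of $[g(2)]_1$, and that $[\sigma_i(y)]_L$ determines $[\rho]_L$ over $g'$. Thus
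\[
\delta_L(\sigma_i(y)\mid\rho)=\delta_L(\sigma_i(y))\geq\delta_L(\rho\mid g')=L.
\]

Since $J_{ij}$ is left $H$-invariant, we conclude that $\delta_\epsilon(J_{ij}(g(2)))=0$ for some $i\neq j$ and some ordinary $\epsilon>0$. So for every $\eta>0$, the point $r$ lies in a definable union of at most $N^\eta$ sets as in Proposition~\ref{prop:closing}, taken at time $\tau_2$ and with $N^\epsilon$ in place of $N$. This union has measure at most $N^{\eta-c_1\epsilon}$. For small $\eta$, this contradicts the typicality of $r$.
\end{proof}

\subsection{From nearly full dimension to equidistribution}
Suppose that part (2) of Theorem~\ref{thm:main} fails. Let $\epsilon$ be given by Proposition~\ref{prop:dim} for $\beta=3n-c_0/(2d)$. Let $s$ be the largest integer such that $N=q^{2s}$ satisfies $N^{1+1/\epsilon}\leq q^{R/C_1}$, and put $\tau=T-s$. Then $s\gg R$, and $N$ is as large as we wish if $A$ is large. By Lemma~\ref{lem:periodic}, $x_0$ is $(\tau,N^{1/\epsilon})$-Diophantine.

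Let $\mathcal S(\varphi)=1$, and put $\psi=\mathsf P_s\varphi-\int\varphi\,dm_X$. Since $a_su_\rho a_\tau u_r=a_Tu_{r+\varpi^{2\tau}\rho}$,
\begin{equation}\label{eq:split}
\int_B\varphi(a_Tu_rx_0)\,dr-\int\varphi\,dm_X=\int_B\psi(a_\tau u_rx_0)\,dr+O(q^{-2\tau}).
\end{equation}
For $w=(w_1,w_2)\in G_1\times G_2$ with $N|w_1-1|$ and $|w_2-1|$ small, conjugation by $a_su_\rho$ gives
\[
|\psi(wx)-\psi(x)|\ll N|w_1-1|+|w_2-1|.
\]

Let $\eta=N^{-\epsilon_1}$, where $0<\epsilon_1\leq\epsilon$ is a small constant, and put
\[
\mathcal Z=\{g\in G:|g|\leq1/\eta,\ |\psi(g\Gamma)|>\eta\}.
\]
Let $\Theta$ be a maximal $N^{-1}$-separated subset of the projection of $\mathcal Z$ to $G_1$. Choose a point $g\in\mathcal Z$ above each point of $\Theta$. The sets
\[
\{wg:|w_1-1|\leq\eta^2/N,\ |w_2-1|\leq\eta^2\}
\]
are disjoint, each has Haar measure $\gg\eta^{O(1)}N^{-3nd}$, and $|\psi|>\eta/2$ on them. Their union maps to $X$ with multiplicity at most $\eta^{-O(1)}$. By \eqref{eq:gap} and Chebyshev's inequality,
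\[
\#\Theta\ll\eta^{-O(1)}N^{3nd-c_0}.
\]
If $\epsilon_1$ is small, this gives $\#\Theta\leq N^{d\beta}$.

By Proposition~\ref{prop:dim}, the point $a_\tau u_rx_0$ lies in $\mathcal Z\Gamma$ only for $r$ in a set of measure at most $N^{-\epsilon}$. By \eqref{eq:nondiv}, it lies outside $X(1/\eta)$ only for $r$ in a set of measure $\ll\eta^c$. For all other $r$ we have $|\psi(a_\tau u_rx_0)|\leq\eta$. Hence \eqref{eq:split} is $\ll\eta^c$. Since $s\gg R$ and $R$ is large, part (1) holds for a suitable $\kappa>0$. \qed

\end{document}
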